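# Large deviations of the extreme eigenvalues of sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact exponential rate of the lower tail of the smallest eigenvalue of $K=N^{-1}\sum_{i=1}^N g_ig_i^\top$, for i.i.d. isotropic vectors $g_i\in\mathbb R^n$ with $n/N\to\gamma<1$. The only hypothesis is a weak law of large numbers for quadratic forms. The coordinates may be dependent, and no moment beyond the second is needed. The rate is an explicit functional of the one-dimensional marginals. For i.i.d. sub-Gaussian entries with regular tails, including all bounded entries, we also find the rate of the upper tail of the largest eigenvalue, without the sharp sub-Gaussian condition of Guionnet and Husson. Examples include sign matrices and log-concave samples. The proofs control the non-Gaussian part of the law by a subexponential set of test vectors. This reduces both problems to a Gaussian matrix with one exceptional column, or one exceptional column and row.

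## 1. Introduction

### 1.1. Sample covariance matrices and the Marchenko–Pastur edges

The extreme eigenvalues of a sample covariance matrix govern the stability of least squares, the distortion of random embeddings, and the error of tests for principal components. Let $g_1,\dots,g_N$ be independent copies of $g\in\mathbb R^n$ with $\mathbb E gg^\top=I$, and set
$$K=\frac1N\sum_{i=1}^N g_ig_i^\top=\frac1N A^\top A,\qquad A=[g_1,\dots,g_N]^\top\in\mathbb R^{N\times n}.$$
Suppose $n/N\to\gamma\in(0,1]$. If quadratic forms in $g$ obey a weak law of large numbers, the spectrum of $K$ follows the Marchenko–Pastur law $\mu_\gamma$ on $[\lambda_-,\lambda_+]$, where $\lambda_\pm=(1\pm\sqrt\gamma)^2$ [BZ08, Yas16]. Under additional tail conditions the extreme eigenvalues converge to $\lambda_\pm$ [BY93, Tik15, CT18].

### 1.2. Large deviations: from Gaussian to sub-Gaussian entries

For Gaussian $g$, an eigenvalue at a fixed point $\lambda$ outside $[\lambda_-,\lambda_+]$ has probability $e^{-NI_0(\lambda)+o(N)}$. The function $I_0$ is computed from the joint eigenvalue density [BDG01, MV09, KP10].

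Guionnet and Husson [GH20] showed that the upper tail of $\lambda_{\max}(K)$ has the same rate for i.i.d. *sharp* sub-Gaussian entries, meaning $\mathbb Ee^{u\xi}\le e^{u^2/2}$ for all $u$. Husson and McKenna [HM24] extended this to general population covariance. The condition is restrictive: it fails whenever $\mathbb E\xi^3\ne0$ or $\mathbb E\xi^4>3$.

For the lower tail of $\lambda_{\min}(K)$, bounds of the form $e^{-cN}$ hold in great generality [LPRT05, RV09, KM15, Oli16]. Exact rates were studied in [FHK08] for $n$ much smaller than $N$.

### 1.3. Beyond the universal rate: the main question

To our knowledge, the exact lower-tail rate for $n\asymp N$ was not known for any non-Gaussian entry distribution, not even for random signs. The upper-tail rate was known only in the sharp sub-Gaussian class. We address both gaps.

> *What is the exact exponential cost of an outlying eigenvalue, and which features of the law of $g$ determine it?*

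Our starting point is an idea of Fan, Ma, Paquette and Wang [FMPW26], developed there to prove local laws. They replace independence of coordinates by concentration of quadratic forms, and they control higher cumulants through a small deterministic set $\mathcal U$ of test vectors. They assume that such a set of polynomial size exists. At speed $N$ we can afford $e^{o(n)}$ test vectors, and we prove that a set of this size, adequate for our purpose, always exists.

### 1.4. Main contributions

(i) **Lower tail under concentration of quadratic forms** (Theorem 2.1). We obtain the exact rate for $\lambda_{\min}(K)$. In particular, the limiting rate exists for every i.i.d. entry distribution with finite variance.

(ii) **Upper tail beyond the sharp sub-Gaussian class** (Theorem 2.3). We obtain the exact rate for $\lambda_{\max}(K)$ for i.i.d. sub-Gaussian entries with regular tails.

(iii) **Evaluation in examples** (Section 2.5). For sign matrices, the lower-tail rate is Gaussian near the edge, and near zero it is a different, explicit function. For all isotropic log-concave samples with $0.95\le\gamma<1$, it is Gaussian everywhere.

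(iv) **Comparison at exponential scale** (Section 3). We cover the sphere by $e^{o(n)}$ pieces. On each piece, the samples can be made Gaussian outside a single direction at a cost $e^{o(N)}$ in probability.

### 1.5. Related work

**Wigner matrices.** Augeri, Guionnet and Husson [AGH21] found non-universal rates outside the sharp sub-Gaussian class. Cook, Ducatez and Guionnet [CDG23] proved full large deviation principles for sub-Gaussian Wigner matrices under regularity conditions on the entries. Their work is the closest precedent for Theorem 2.3, and we share with it the separation of an eigenvector into large and small coordinates. Their method uses spherical integrals and independent entries. Rank-one deformations of Gaussian ensembles were treated in [Mai07].

**Dependent coordinates.** After [FMPW26], concentration of quadratic forms alone was shown to imply the anisotropic local law [MM26] and Tracy–Widom fluctuations [CL26]. These results describe typical behaviour and do not give rates at speed $N$.

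**Gaussian equivalence.** Our replacement step follows the Lindeberg arguments of [OT18, MS22], including the polynomial approximation used in [MS22]. Surrogate models that retain a low-dimensional non-Gaussian component appear in [WHL+25, YLTL26]. These works also concern typical values.

**Low-complexity gradients.** Covering the range of a gradient by $e^{o(n)}$ points is the organizing idea of nonlinear large deviations [CD16, Eld18]. We apply it to the characteristic function of a single sample.

### 1.6. Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $S^{n-1}$ for the unit sphere. The pairing $\langle\cdot,\cdot\rangle$ is bilinear. For $v\in S^{n-1}$, set $P_v=I-vv^\top$. Following [FMPW26], $\|w\|_{\mathcal U}=\max_{u\in\mathcal U}|\langle u,w\rangle|$. We use the convention $\infty\cdot0=0$.

## 2. Main results

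### 2.1. Assumptions

**Assumption 1** (Basic setting). The vectors $g_i$ are independent copies of $g$, whose law may depend on $n$. Moreover $\mathbb Egg^\top=I$, $n\le N$, and $n/N\to\gamma\in(0,1]$.

**Assumption 2** (Weak law for quadratic forms).
$$\Delta_n:=\sup_{\|B\|\le1}\ n^{-1}\,\mathbb E\,|g^\top Bg-\operatorname{Tr}B|\longrightarrow0 .$$

Convergence in probability along every bounded sequence of matrices suffices, since it makes $|g|^2/n$ uniformly integrable. Assumption 2 holds for i.i.d. centered entries with a fixed law of variance one, by truncation. It holds for isotropic log-concave vectors [PP09]. It also holds for every isotropic vector satisfying [FMPW26, Assumption 2].

For the upper tail we use the following stronger hypothesis.

**Assumption 3** (Regular sub-Gaussian entries). The coordinates of $g$ are independent copies of a fixed variable $\xi$ with mean zero and variance one. For some $\rho\in(0,\infty]$,
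$$\lim_{x\to\infty}x^{-2}\log\mathbb P[\xi>x]=\lim_{x\to\infty}x^{-2}\log\mathbb P[\xi<-x]=-\rho .$$

Every bounded $\xi$ satisfies the tail condition with $\rho=\infty$.

### 2.2. The Gaussian rate and the marginal rates

For $\lambda>0$ outside $(\lambda_-,\lambda_+)$, the Gaussian rate is
$$I_0(\lambda)=\left|\int_{\lambda_\pm}^{\lambda}\frac{\sqrt{(x-\lambda_-)(x-\lambda_+)}}{2x}\,dx\right|,$$
where the integral starts at the nearer edge. Put $h(s)=\frac12(s-1-\log s)$ for $s>0$, and $h(s)=\infty$ otherwise.

The marginals of $g$ enter through the Cramér transforms
$$\Lambda_v^\pm(s)=\sup_{\theta\ge0}\big\{\pm\theta s-\log\mathbb Ee^{\pm\theta\langle g,v\rangle^2}\big\},\qquad \Lambda_n^\pm(s)=\inf_{v\in S^{n-1}}\Lambda_v^\pm(s).$$
These are monotone in $s$ and vanish at $s=1$. For i.i.d. entries with a fixed law, $\Lambda_n^\pm$ decreases with $n$, and we denote its limit by $\Lambda^\pm$.

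### 2.3. Lower tail of the smallest eigenvalue

For $0<\lambda<\lambda_-$ and $s\ge0$, define
$$J_-(\lambda;s)=\frac12\int_\lambda^{\max(s,\lambda)}\Big(\frac1u-1-\frac{\gamma}{u-\lambda}\Big)_+du. \tag{2.1}$$

**Theorem 2.1.** Suppose Assumptions 1 and 2 hold with $\gamma<1$. For every $\lambda\in(0,\lambda_-)$,
$$-\frac1N\log\mathbb P[\lambda_{\min}(K)\le\lambda]=I_n^-(\lambda)+o(1),\qquad I_n^-(\lambda):=\inf_{0<s\le1}\big\{\Lambda_n^-(s)+J_-(\lambda;s)\big\}.$$

The first term is the cheapest cost of reducing the sample variance to $s$ in one deterministic direction. The second is the cost of the remaining displacement, and it does not depend on the law of $g$. Taking the infimum over $n$ gives the following.

**Corollary 2.2.** Let $\gamma<1$, and let the entries of $A$ be i.i.d. with a fixed law of mean zero and variance one. For $\lambda\in(0,\lambda_-)$,
$$\lim_{n\to\infty}-\frac1N\log\mathbb P[\lambda_{\min}(K)\le\lambda]=I^-(\lambda):=\inf_{0<s\le1}\big\{\Lambda^-(s)+J_-(\lambda;s)\big\}.$$

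The integrand in (2.1) is positive exactly between the roots $s_-(\lambda)<s_+(\lambda)$ of $u^2-(1+\lambda-\gamma)u+\lambda$. These satisfy
$$\lambda<s_-<s_+<1-\gamma,\qquad (s_--\lambda)(s_+-\lambda)=\gamma\lambda,\qquad (s_+-s_-)^2=(\lambda-\lambda_-)(\lambda-\lambda_+).$$
Hence $\partial_\lambda J_-(\lambda;1)=-(s_+-s_-)/(2\lambda)=I_0'(\lambda)$. Both functions vanish at $\lambda_-$, so
$$J_-(\lambda;s)=0\ \text{ for } s\le s_-,\qquad J_-(\lambda;s)=I_0(\lambda)\ \text{ for } s\ge s_+. \tag{2.2}$$
Evaluating the integral between the roots gives an equivalent form of the rate:
$$I_n^-(\lambda)=I_0(\lambda)-\sup_{s_-\le s\le s_+}\Big(h(s)-\Lambda_n^-(s)-h(s_+)-\frac\gamma2\log\frac{s_+-\lambda}{s-\lambda}\Big)_+ . \tag{2.3}$$

### 2.4. Upper tail of the largest eigenvalue

For $\tau=(s,t,c)$, put $H(\tau)=h(s)+\gamma h(t/\gamma)+c^2/2$. Given $x,s,t>0$, $c\in\mathbb R$ and $\alpha,\beta\in(-1,1)$, define $\tau'=(s',t',c')$ by
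$$\begin{aligned}
c&=\sqrt x\,\alpha\beta+\sqrt{(1-\alpha^2)(1-\beta^2)}\;c',\\
s+c^2&=x\alpha^2+(1-\alpha^2)(s'+c'^2),\\
t+c^2&=x\beta^2+(1-\beta^2)(t'+c'^2).
\end{aligned}\tag{2.4}$$
For $\lambda>\lambda_+$, set
$$Q(x,\tau)=\min_{\alpha,\beta}\Big\{H(\tau')-\frac\gamma2\log(1-\alpha^2)-\frac12\log(1-\beta^2)\Big\},$$
$$J_+(\lambda;\tau)=\min_{x\ge\lambda}\{I_0(x)+Q(x,\tau)\}-H(\tau).$$
The choice $\alpha=\beta=0$ shows $0\le Q\le H(\tau)$. Both minima can therefore be restricted, locally uniformly, to compact sets. It follows that $Q$ and $J_+$ are continuous, and that $J_+(\lambda;\tau)\le I_0(\lambda)$.

**Theorem 2.3.** Suppose Assumptions 1 and 3 hold. For every $\lambda>\lambda_+$,
$$\lim_{n\to\infty}-\frac1N\log\mathbb P[\lambda_{\max}(K)\ge\lambda]=I^+(\lambda),$$
where
$$I^+(\lambda):=\inf_{s\ge1,\ t\ge\gamma,\ c\ge0}\big\{\Lambda^+(s)+\gamma\Lambda^+(t/\gamma)+\rho c^2+J_+(\lambda;s,t,c)\big\}.$$

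The first three terms are the costs of a long combination of columns, a long combination of rows, and large entries where the two meet. The case $n>N$ follows by transposition.

**Remark 2.4.** For sharp sub-Gaussian entries, $\Lambda^+\ge h$ on $[1,\infty)$ and $\rho\ge1/2$. Then $I^+\ge\inf_\tau(H+J_+)\ge I_0$. The choice $\tau=(1,\gamma,0)$ always gives $I^+\le I_0$. So $I^+=I_0$ in this case, in agreement with [GH20].

### 2.5. Examples

In this section Assumptions 1 and 2 hold with $\gamma<1$. The proofs are in Section 5.

**Proposition 2.5** (Universality near the edge). Suppose the variables $\langle g,v\rangle^2$ are uniformly integrable over $n$ and $v\in S^{n-1}$. Then there is $\lambda_*<\lambda_-$ such that $I_n^-=I_0$ on $[\lambda_*,\lambda_-)$ for all $n$.

**Proposition 2.6** (Log-concave samples). If $g$ is centered and log-concave and $\gamma\ge0.95$, then $I_n^-=I_0$ on all of $(0,\lambda_-)$.

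**Proposition 2.7** (Sign matrices). For i.i.d. uniform $\pm1$ entries, there is $\lambda_0(\gamma)>0$ such that for $0<\lambda\le\lambda_0$,
$$I^-(\lambda)=\min_{0<s\le1}\Big\{\frac s2\log s+\frac{2-s}2\log(2-s)+J_-(\lambda;s)\Big\}<\log2 .$$

Since $I_0(\lambda)\to\infty$ as $\lambda\to0$, the lower tail for sign matrices is not universal, although the upper tail is.

### 2.6. Negative examples

Let $g=\chi z$, where $z$ is standard Gaussian and $\chi$ is an independent scalar with $\mathbb E\chi^2=1$.

First take $\chi^2$ uniform on $\{0,2\}$ and $1/2<\gamma<1$. Then $K$ is singular with high probability, while $I_n^-(\lambda)$ is a positive constant. So Assumption 2 cannot be dropped from Theorem 2.1.

Next let $\chi^2$ equal a large constant $R$ with probability $1/n$, and $(n-R)/(n-1)$ otherwise. Assumption 2 holds and all marginals are asymptotically Gaussian. Yet $\lambda_{\max}(K)\ge R\gamma/2$ with probability bounded below. The upper tail thus depends on rare behaviour of single samples, which Assumption 2 does not see. We do not treat it for dependent coordinates.

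### 2.7. Proof ideas

Consider the vector field
$$V(x)=\mathbb E\big[(g-ix)e^{i\langle g,x\rangle}\big]\in\mathbb C^n,$$
which vanishes for standard Gaussian $g$. For centered $g$ it formally equals
$$\mathbb Ee^{i\langle g,x\rangle}\sum_{k\ge3}\frac{i^{k-1}}{(k-1)!}\,\kappa_k(x,\dots,x,\,\cdot\,),$$
where $\kappa_k$ is the $k$-th cumulant tensor. The cumulant hypothesis of [FMPW26] bounds each $\kappa_k(x,\dots,x,w)$ in terms of a norm $\|w\|_{\mathcal U}$. We prove a bound of this type for the resummed quantity $\langle V(x),w\rangle$.

By Assumption 2, the value $V(x)$ can be recovered from $x$ corrupted by strong Gaussian noise. A very noisy Gaussian channel carries little information, so $V$ takes only $e^{o(n)}$ distinguishable values. These values are the test vectors.

Every unit vector then splits into a multiple of one of $e^{o(n)}$ directions $v$ and a remainder that the test vectors do not detect. A union bound over $v$ is free at speed $N$. For fixed $v$, we replace the samples one at a time by vectors that are Gaussian orthogonally to $v$, each time with a small *multiplicative* error. The resulting bordered Gaussian matrix can be analysed exactly.

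## 3. Comparison lemmas

We state three lemmas and then prove them. Assumption 1 is in force throughout. Define the closed, convex, symmetric set
$$\mathcal W_\varepsilon=\{w\in\mathbb R^n:\ |\langle V(y),w\rangle|\le\varepsilon\ \text{ for all } |y|\le1/\varepsilon\},$$
and for $v\in S^{n-1}$ let $T_\varepsilon(v)=\{x\in S^{n-1}:P_vx\in\mathcal W_\varepsilon\}$.

**Lemma 3.1** (Test vectors). Suppose Assumption 2 holds, and fix $\varepsilon>0$.

(a) There are a constant $\eta>0$ and a subset $\mathcal U$ of the unit ball, with $|\mathcal U|=e^{o(n)}$, such that $|w|\le1$ and $\|w\|_{\mathcal U}\le\eta$ imply $w\in\mathcal W_\varepsilon$.

(b) There is $\mathcal V\subset S^{n-1}$ with $|\mathcal V|=e^{o(n)}$ and $S^{n-1}=\bigcup_{v\in\mathcal V}T_\varepsilon(v)$.

(c) Under Assumption 3 one may take $\mathcal U=\{e_1,\dots,e_n\}$. Each $v\in\mathcal V$ then has at most $L(\varepsilon)$ nonzero coordinates, with $L(\varepsilon)$ independent of $n$.

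Let $g^v=\langle g,v\rangle v+P_vz$, with $z\sim N(0,I)$ independent of $g$. This vector is again isotropic. Let $A^v$ and $K^v$ be built from independent copies of $g^v$. For $M\ge1$, put $\ell_M(u)=\min(u^2,M)$.

**Lemma 3.2** (Replacement). For $M\ge1$ and $\delta\in(0,1)$, there is $\varepsilon=\varepsilon(M,\delta)>0$ with the following property for all $N\ge2$. Let $v\in S^{n-1}$, $N'\le N$, $\ell\in\{\ell_M,-\ell_M\}$, and let $r:S^{n-1}\to\mathbb R$ be continuous. Set
$$\Phi(A)=\max_{x\in T_\varepsilon(v)}\Big\{\frac1N\sum_{i=1}^{N'}\ell(\langle g_i,x\rangle)+r(x)\Big\}.$$
Then for every $\lambda\in\mathbb R$,
$$\mathbb P[\Phi(A)\ge\lambda]\le e^{\delta N}\,\mathbb P[\Phi(A^v)\ge\lambda-\delta]+e^{-N/\delta}.$$
The same holds with $A$ and $A^v$ exchanged.

Next let $Z$ denote a matrix with independent $N(0,1/N)$ entries, and define
$$Y(s)=\begin{pmatrix}\sqrt s\,e_1&Z\end{pmatrix},\qquad Y(\tau)=\begin{pmatrix}c&\sqrt t\,e_1^\top\\ \sqrt s\,e_1&Z\end{pmatrix}.$$
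The first matrix is $N\times n$. The second has $N+O(1)$ rows and $n+O(1)$ columns. By orthogonal invariance, replacing the border vectors by others of the same lengths leaves the law of the singular values unchanged. Put
$$p_-(\lambda;s)=\mathbb P[\lambda_{\min}(Y(s)^\top Y(s))\le\lambda],\qquad p_+(\lambda;\tau)=\mathbb P[\|Y(\tau)\|^2\ge\lambda].$$

The function $p_-$ equals $1$ for $s\le\lambda$. It is nonincreasing in $s$, because $Y(s)Y(s)^\top=se_1e_1^\top+ZZ^\top$. Similarly, $p_+=1$ if $\max(s,t,c^2)\ge\lambda$. The norm of $Y(\tau)$ is convex in its three border entries, and its law does not depend on their signs. Hence
$$p_+(\lambda;s,t,c)\le8\,p_+(\lambda;\tilde s,\tilde t,\tilde c)\quad\text{if } s\le\tilde s,\ t\le\tilde t,\ |c|\le|\tilde c|. \tag{3.1}$$

**Lemma 3.3** (Bordered Gaussian matrices).

(a) If $\gamma<1$, $0<\lambda<\lambda_-$ and $s>0$, then $-N^{-1}\log p_-(\lambda;s)\to J_-(\lambda;s)$.

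(b) If $\lambda>\lambda_+$ and $s,t>0$, then $-N^{-1}\log p_+(\lambda;\tau)\to J_+(\lambda;\tau)$.

### 3.1. Proof of Lemma 3.1

(a) The coordinates of $g$ are orthonormal in $L^2$, so $|\mathbb E[gf]|\le\|f\|_{L^2}$ for every scalar variable $f$. In particular $|V(x)|\le1+|x|$. The field $V$ is $C^1$, with Jacobian
$$DV(x)=i\,\mathbb E\big[(gg^\top-I)e^{i\langle g,x\rangle}\big]+x\,\mathbb E\big[g^\top e^{i\langle g,x\rangle}\big].$$
For real $f$ with $|f|\le1$, the matrix $B=\mathbb E[(gg^\top-I)f]$ has $\|B\|\le2$. Therefore
$$\|B\|_F^2=\mathbb E[(g^\top Bg-\operatorname{Tr}B)f]\le2n\Delta_n.$$
Applying this to the cosine and the sine gives $\|DV(x)\|_F^2\le8n\Delta_n+2|x|^2$.

Fix $R>0$ and let $\zeta\sim N(0,R^2I/n)$. By the Gaussian Poincaré inequality,
$$\mathbb E|V(x+\zeta)-\mathbb EV(x+\zeta)|^2\le\frac{R^2}n\big(8n\Delta_n+2|x|^2+2R^2\big).$$
Write $\omega=e^{-R^2|g|^2/(2n)}$. Integrating over $\zeta$ first, we get
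$$\mathbb EV(x+\zeta)=\mathbb E\big[\big((1+R^2/n)g-ix\big)e^{i\langle g,x\rangle}\omega\big].$$
This differs from $e^{-R^2/2}V(x)$ by at most $(1+|x|)\|\omega-e^{-R^2/2}\|_{L^2}+R^2/n$. Since $|g|^2/n\to1$ in probability, we conclude that
$$\sup_{|x|\le1/\varepsilon}\mathbb E\big|e^{R^2/2}V(x+\zeta)-V(x)\big|^2\to0. \tag{3.2}$$

Let $x_1,\dots,x_m$ be points with $|x_j|\le1/\varepsilon$ whose images under $V$ are more than $\varepsilon/2$ apart. The sets
$$D_j=\{y:|e^{R^2/2}V(y)-V(x_j)|\le\varepsilon/4\}$$
are disjoint. The density of $x_j+\zeta$ relative to $\zeta$ has second moment $e^{n|x_j|^2/R^2}$. By (3.2) and Cauchy–Schwarz, for large $n$,
$$\tfrac14\le\mathbb P[x_j+\zeta\in D_j]^2\le e^{n/(\varepsilon R)^2}\,\mathbb P[\zeta\in D_j].$$
Summing over $j$ gives $m\le4e^{n/(\varepsilon R)^2}$. Since $R$ is arbitrary, a maximal family has $m=e^{o(n)}$.

Let $\mathcal U$ consist of the real and imaginary parts of the vectors $V(x_j)/(1+1/\varepsilon)$ for a maximal family. For $|y|\le1/\varepsilon$ and $|w|\le1$,
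$$|\langle V(y),w\rangle|\le\varepsilon/2+2(1+1/\varepsilon)\|w\|_{\mathcal U}.$$
This proves (a).

(b) We use the energy increment of the weak regularity lemma [FK99]. Given $x\in S^{n-1}$, start from $E=\mathbb Re_1$, and let $w$ be the projection of $x$ onto $E^\perp$. While some $u\in\mathcal U$ has $|\langle u,w\rangle|>\eta/3$, replace $E$ by $E+\mathbb Ru$ and update $w$.

Each step lowers $|w|^2$ by at least $\eta^2/9$. The procedure therefore stops with $\dim E\le L:=1+9/\eta^2$ and $\|w\|_{\mathcal U}\le\eta/3$. At that point $w=P_{v_0}x$ for some unit vector $v_0\in E$. If $v$ is a unit vector with $|v-v_0|\le\eta/3$, then $|P_vx-w|\le2\eta/3$, so $x\in T_\varepsilon(v)$ by (a).

Let $\mathcal V$ be the union of $\eta/3$-nets of the unit spheres of all possible spaces $E$. There are at most $(|\mathcal U|+1)^L$ such spaces, and each net has bounded size.

(c) The function $f(u)=\mathbb E[(\xi-iu)e^{iu\xi}]$ is $C^2$ and satisfies $f(0)=f'(0)=0$ and $|f(u)|\le1+|u|$. So $|f(u)|\le Cu^2$. By independence, the $a$-th coordinate of $V(y)$ has modulus at most $|f(y_a)|$. Hence $|\langle V(y),w\rangle|\le C|y|^2\|w\|_\infty$, and the coordinate vectors satisfy (a). The spaces $E$ in (b) are then coordinate subspaces. ∎

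### 3.2. Proof of Lemma 3.2

**Characteristic functions.** We first show that for $x_1,\dots,x_p\in T_\varepsilon(v)$, $u\in\mathbb R^p$ and $y=\sum_ju_jx_j$,
$$\big|\mathbb Ee^{i\langle g,y\rangle}-\mathbb Ee^{i\langle g^v,y\rangle}\big|\le2\min(1,\varepsilon\|u\|_1). \tag{3.3}$$
We may assume $\|u\|_1\le1/\varepsilon$. Write $y=y_0+w$ with $w=P_vy\in\|u\|_1\mathcal W_\varepsilon$. Since $w\perp y_0$,
$$\frac d{d\sigma}\Big[e^{(\sigma^2-1)|w|^2/2}\,\mathbb Ee^{i\langle g,y_0+\sigma w\rangle}\Big]=i\,e^{(\sigma^2-1)|w|^2/2}\,\langle V(y_0+\sigma w),w\rangle.$$
For $\sigma\in[0,1]$ we have $|y_0+\sigma w|\le1/\varepsilon$, so the right side has modulus at most $\varepsilon\|u\|_1$. The bracket equals $\mathbb Ee^{i\langle g^v,y\rangle}$ at $\sigma=0$ and $\mathbb Ee^{i\langle g,y\rangle}$ at $\sigma=1$. This proves (3.3).

**Discretization.** Put $\Gamma=2+1/\delta$. For $\eta\in(0,1)$, let
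$$W=\max_{|w|\le\eta}\sum_{i\le N}\min(|\langle g_i,w\rangle|,1).$$
Symmetrization, contraction and isotropy give $\mathbb EW\le\eta N+2\eta\sqrt{nN}\le3\eta N$. Omitting one summand lowers $W$ by an amount in $[0,1]$, and these amounts sum to at most $W$. The inequality for self-bounding functions [BLM13, Theorem 6.12] therefore gives $\log\mathbb Ee^{\theta W}\le(e^\theta-1)\mathbb EW$. Choosing $\theta$ large and then $\eta$ small, depending only on $M$ and $\delta$, we obtain
$$\mathbb P[2MW>\delta N/6]\le e^{-\Gamma N}.$$

Partition $T_\varepsilon(v)$ into at most $(5/\eta)^n$ sets of diameter at most $\eta$. In each set choose a point that maximizes $r$ to within $\delta/6$, and let $T'$ be the set of chosen points. With $b=3\log(5/\eta)/\delta$, define
$$F(A)=\frac1{bN}\log\sum_{x\in T'}\exp\Big(b\sum_{i\le N'}\ell(\langle g_i,x\rangle)+bNr(x)\Big).$$
Since $|\ell(u)-\ell(u')|\le2M\min(|u-u'|,1)$, we have
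$$\mathbb P[|F-\Phi|>\delta/3]\le e^{-\Gamma N}. \tag{3.4}$$
Only isotropy was used, so (3.4) holds for both $A$ and $A^v$.

**Replacing one sample.** Let
$$\chi(u)=\exp\big(-3\Gamma N(\lambda-\delta/3-u)_+/\delta\big).$$
Condition on all rows except the $i$-th. Then $F=F_0+(bN)^{-1}\log S(g_i)$, where
$$S(g)=\int e^{b\ell(\langle g,x\rangle)}\,\pi(dx)\in[e^{-bM},e^{bM}].$$
The number $F_0$ and the probability measure $\pi$ on $T'$ depend only on the other rows.

The function $\log\chi$ is $3\Gamma N/\delta$-Lipschitz. Hence $\chi(F)=\chi(F_0)f(S(g_i))$, where $f$ is $C$-Lipschitz and takes values in $[1/C,C]$, for some $C=C(M,\delta)$. By Bernstein approximation, such functions can be approximated to any fixed accuracy by polynomials of uniformly bounded degree and coefficients.

The function $e^{b\ell}$ is a constant plus a compactly supported Lipschitz function. It is therefore the Fourier transform of a finite complex measure $\nu$. By (3.3),
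$$|\mathbb ES(g)^p-\mathbb ES(g^v)^p|\le2\int\min(1,\varepsilon\|u\|_1)\,|\nu|^{\otimes p}(du).$$
The right side does not depend on $n$, $v$ or $\pi$, and it tends to $0$ with $\varepsilon$. For small $\varepsilon=\varepsilon(M,\delta)$, we thus have
$$e^{-\delta}\le\mathbb Ef(S(g))\big/\mathbb Ef(S(g^v))\le e^\delta.$$

Replacing the rows in turn gives $\mathbb E\chi(F(A))\le e^{\delta N}\mathbb E\chi(F(A^v))$. Now $\chi=1$ on $[\lambda-\delta/3,\infty)$, and $\chi\le e^{-\Gamma N}$ on $(-\infty,\lambda-2\delta/3]$. Together with (3.4), this yields
$$\mathbb P[\Phi(A)\ge\lambda]\le e^{\delta N}\big(\mathbb P[\Phi(A^v)\ge\lambda-\delta]+3e^{-\Gamma N}\big),$$
which implies the claim. The argument is symmetric in $A$ and $A^v$. ∎

### 3.3. Proof of Lemma 3.3

We isolate one eigenvalue, as in [BDG01], and keep track of its singular vectors. In part (b), adding Gaussian rows increases the norm and deleting Gaussian columns decreases it. After a rescaling by $1+O(1/N)$, it therefore suffices to treat $N\times n$ matrices with $n\le N$.

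Let $X$ be $N\times n$ with independent $N(0,1/N)$ entries, and let $x_1,\dots,x_n$ be the eigenvalues of $X^\top X$. Their joint density is proportional to
$$\prod_jx_j^{(N-n-1)/2}e^{-Nx_j/2}\prod_{j<l}|x_j-x_l|,$$
and the singular vectors are Haar distributed independently of them. With the Laguerre normalization [AGZ10], this gives for $f\ge0$
$$\mathbb E\sum_jf(x_j,X)=\int_0^\infty w_N(x)\,\mathbb E\big[D(x)f(x,\sqrt x\,yu^\top+X')\big]dx, \tag{3.5}$$
$$w_N(x)=\frac{\sqrt\pi\,(N/2)^{(N+n-1)/2}}{\Gamma(n/2)\,\Gamma(N/2)}\,x^{(N-n-1)/2}e^{-Nx/2}.$$
Here $u\in S^{n-1}$ and $y\in S^{N-1}$ are independent and uniform. Given these vectors, $X':u^\perp\to y^\perp$ is Gaussian with entry variance $1/N$. The factor $D(x)=|\det(x-X'^\top X')|$ is computed on $u^\perp$.

Let $U(x)=\int\log|x-x'|\,\mu_\gamma(dx')$, a continuous function. Stirling's formula and the classical evaluation of $U$ give
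$$N^{-1}\log w_N(x)+\gamma U(x)\to-h(x)-\tfrac\gamma2\big(\log(\gamma x)-1\big)+\gamma U(x)=-I_0(x), \tag{3.6}$$
locally uniformly for $x>0$ outside $(\lambda_-,\lambda_+)$. We also use the following concentration fact [GZ00]: the spectral distributions of $X^\top X$ and $X'^\top X'$ leave a fixed weak neighbourhood of $\mu_\gamma$ with probability that is superexponentially small in $N$.

**Part (b).** Let
$$\tau(X)=\Big(\sum_{i>1}X_{i1}^2,\ \sum_{a>1}X_{1a}^2,\ X_{11}\Big).$$
This triple satisfies a large deviation principle with rate $H$. Moreover $\mathbb P[\|X\|^2\ge\lambda\mid\tau(X)]=p_+(\lambda;\tau(X))$.

On the right side of (3.5), put $\alpha=u_1$ and $\beta=y_1$. Let $\tau'$ be the analogous triple for $X'$, taken with respect to the normalized projections of the first coordinate vectors onto $u^\perp$ and $y^\perp$. The variables $\alpha,\beta,\tau'$ are independent. They satisfy a large deviation principle whose good rate function is the expression minimized in $Q$. The triple $\tau(\sqrt x\,yu^\top+X')$ is the continuous function of $(x,\alpha,\beta,\tau')$ given by (2.4).

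Let $B$ be a small closed ball centered at $\tau$, and let $P_B=\mathbb P[\|X\|^2\ge\lambda,\ \tau(X)\in B]$. We claim that
$$\limsup_n N^{-1}\log P_B\le-\inf_{x\ge\lambda,\ \tilde\tau\in B}\{I_0(x)+Q(x,\tilde\tau)\}, \tag{3.7}$$
$$\liminf_n N^{-1}\log P_B\ge-\inf_{x>\lambda}\{I_0(x)+Q(x,\tau)\}. \tag{3.8}$$

For (3.7), restrict to the event that $\|X\|^2\le C_0$ and the spectral distribution is close to $\mu_\gamma$. For large $C_0$, the complement has an arbitrarily large exponential rate. On this event, truncating the logarithm from below shows
$$\prod_{l\ne j}|x_j-x_l|\le e^{n(U(x_j)+\delta)}\quad\text{for all }j,$$
with $\delta$ as small as we like. Insert the indicator of this event in (3.5). Then (3.6) and the large deviation upper bound give (3.7).

For (3.8), fix $x_0>\lambda$. Choose a short interval $\mathcal I\subset(\lambda,\infty)$ around $x_0$ and a neighbourhood $O$ of a minimizer $(\alpha,\beta,\tau')$ in $Q(x_0,\tau)$, such that (2.4) maps $\mathcal I\times O$ into $B$. By (3.5),
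$$nP_B\ge\inf_{\mathcal I}w_N\cdot\mathbb E\Big[\mathbf 1_O\int_{\mathcal I}D(x)\,dx\Big].$$
By Jensen's inequality, the inner integral is at least $|\mathcal I|\exp(\operatorname{Tr}\psi(X'^\top X'))$, where
$$\psi(x')=|\mathcal I|^{-1}\int_{\mathcal I}\log|x-x'|\,dx$$
is continuous and bounded below. If $\mathcal I$ is short enough, this trace exceeds $n(U(x_0)-\delta)$ outside a superexponentially small event. The large deviation lower bound for $O$ gives (3.8).

Finally, for any $\delta>0$ and all sufficiently small $B$,
$$p_+(\lambda+\delta;\tau)\le P_B\big/\mathbb P[\tau(X)\in B]\le p_+(\lambda-\delta;\tau),$$
because $\|Y(\tilde\tau)-Y(\tau)\|$ is small for $\tilde\tau\in B$. Shrinking $B$ and using the continuity of $Q$, $H$ and $J_+$ proves (b).

**Part (a).** Repeat the argument for eigenvalues $x\le\lambda$, with the single statistic $s=|Xe_1|^2$. Relation (2.4) becomes $s=x\alpha^2+(1-\alpha^2)s'$, where $s'$ has rate $h$. Values of $x$ near zero are negligible because of the factor $x^{(N-n-1)/2}$. The resulting rate is $\min_{0<x\le\lambda}j(x,s)$, where
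$$j(x,s)=I_0(x)-h(s)+\min_{|\alpha|<1}\Big\{h\Big(\frac{s-x\alpha^2}{1-\alpha^2}\Big)-\frac\gamma2\log(1-\alpha^2)\Big\}.$$

Put $\phi_x(u)=h(u)+\frac\gamma2\log(u-x)$. For $s>x$ we have $1-\alpha^2=(s-x)/(s'-x)$, so
$$j(x,s)=I_0(x)-\phi_x(s)+\min_{s'\ge s}\phi_x(s').$$
Note that $J_-(x;s)=\int_x^s(-\phi_x')_+$. For $s\ge s_-(x)$ the minimum is attained at $\max(s,s_+(x))$, and (2.2) gives $j(x,s)=J_-(x;s)$.

The integrand in (2.1) decreases as $\lambda$ increases. So $s_-(x)$ is nondecreasing in $x$, and $J_-(x;s)$ is nonincreasing in $x$. This proves (a) for $s\ge s_-(\lambda)$. The rate vanishes at $s=s_-(\lambda)$, and monotonicity of $p_-$ covers smaller $s$. ∎

## 4. Proofs of the main results

### 4.1. Bounds for lower tails

Write $m_M(A)=\min_{x\in S^{n-1}}N^{-1}\sum_i\ell_M(\langle g_i,x\rangle)$.

**Lemma 4.1.** For i.i.d. isotropic rows and $\lambda\le1$,
$$\mathbb P[m_M(A)\le\lambda]\le2(eM)^{N/M}\,\mathbb P[\lambda_{\min}(K)\le\lambda+2/M].$$

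*Proof.* If $m_M(A)\le\lambda$, then at most $k=\lfloor N/M\rfloor$ terms are truncated at a minimizer. So for some set $\mathsf I$ of $k$ rows,
$$\min_{x\in S^{n-1}}\sum_{i\notin\mathsf I}\langle g_i,x\rangle^2\le N\lambda.$$
There are at most $(eM)^{N/M}$ such sets. For fixed $\mathsf I$, choose a minimizer $x$ that depends only on the rows outside $\mathsf I$. By Markov's inequality, $\sum_{i\in\mathsf I}\langle g_i,x\rangle^2\le2k$ with conditional probability at least $1/2$. ∎

The next lemma is Cramér's lower bound, made uniform in the law.

**Lemma 4.2.** Let $\delta\in(0,1)$ and $\Gamma\ge1$. If $N\ge N_0(\delta,\Gamma)$ and $\Lambda_v^-(s)\le\Gamma$, then
$$\mathbb P[v^\top Kv\le s+2\delta]\ge e^{-N(\Lambda_v^-(s)+3\delta)}.$$

*Proof.* Let $W=\langle g,v\rangle^2$ and $L(\theta)=-\log\mathbb Ee^{-\theta W}$. The function $L$ is concave, and $0\le\theta L'(\theta)\le L(\theta)\le\theta$. If $L'(\theta)\ge s+\delta$, then $\theta\delta\le L(\theta)-\theta s\le\Gamma$.

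Let $\theta$ be the smallest number in $[\delta,\infty)$ with $L'(\theta)\le s+\delta$. Then $\theta\le\Gamma/\delta$. Either $\theta=\delta$ or $L'(\theta)=s+\delta$, and in both cases $L(\theta)-\theta L'(\theta)\le\Lambda_v^-(s)+\delta$.

Under the tilted law $e^{L(\theta)-\theta W}d\mathbb P$, the variable $W$ has mean $L'(\theta)$ and second moment at most $e^{\Gamma/\delta}\delta^{-2}$. By Chebyshev's inequality, $|v^\top Kv-L'(\theta)|\le\delta^2/\Gamma$ with tilted probability at least $1/2$. On this event, the original law has density at least $e^{-N(\Lambda_v^-(s)+2\delta)}$ relative to the tilted one. ∎

### 4.2. Proof of the lower tail (Theorem 2.1)

Put
$$P(\lambda)=\mathbb P[\lambda_{\min}(K)\le\lambda],\qquad \widetilde P(\lambda)=\sup_{v\in S^{n-1}}\mathbb P[\lambda_{\min}(K^v)\le\lambda].$$

**Step 1: Reduction to one exceptional column.** We show that for small $\delta>0$ and large $n$,
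$$P(\lambda)\le e^{3\delta N}\big(\widetilde P(\lambda+2\delta)+e^{-N/\delta}\big),\qquad \widetilde P(\lambda)\le e^{3\delta N}\big(P(\lambda+2\delta)+e^{-N/\delta}\big). \tag{4.1}$$
Choose $M$ with $2/M\le\delta$ and $(eM)^{1/M}\le e^\delta$. Take $\varepsilon$ from Lemma 3.2, and then $\mathcal U$ and $\mathcal V$ from Lemma 3.1.

If $\lambda_{\min}(K)\le\lambda$, the minimum of the truncated form over $T_\varepsilon(v)$ is at most $\lambda$ for some $v\in\mathcal V$. Take a union bound over $v$, and apply Lemma 3.2 with $\ell=-\ell_M$ and $r=0$. Then enlarge $T_\varepsilon(v)$ to the sphere and apply Lemma 4.1 to $A^v$. This gives the first inequality.

For the second, fix any $v$. The law of $A^v$ is invariant under right multiplication by orthogonal maps fixing $v$. We may therefore choose a bottom eigenvector $x$ such that $P_vx$ is rotation invariant in $v^\perp$, conditionally on the eigenvalue.

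Since $|\mathcal U|=e^{o(n)}$, concentration on the sphere gives $\|P_vx\|_{\mathcal U}\le\eta$ with conditional probability at least $1/2$, uniformly in $v$. In that case $x\in T_\varepsilon(v)$. Now apply Lemma 3.2 in the reverse direction, followed by Lemma 4.1 for $A$. This proves (4.1).

**Step 2: Evaluation.** Conditioning on $A^vv$ gives
$$\mathbb P[\lambda_{\min}(K^v)\le\lambda]=\mathbb E\,p_-(\lambda;v^\top Kv).$$
Take a grid $0<s_1<\dots<s_q=1$ with $s_1\le\lambda$. Monotonicity of $p_-$ and Chernoff's bound show that this expectation is at most
$$e^{-N\Lambda_n^-(s_1)}+\sum_{j<q}e^{-N\Lambda_n^-(s_{j+1})}p_-(\lambda;s_j)+p_-(\lambda;1).$$
Apply Lemma 3.3(a) and refine the grid. This gives $\widetilde P(\lambda)\le e^{-NI_n^-(\lambda)+o(N)}$.

Conversely, the expectation is at least $\mathbb P[v^\top Kv\le s+2\delta]\,p_-(\lambda;s+2\delta)$. Choose $v$ and $s$ nearly optimal in $I_n^-(\lambda)$. Since $I_n^-\le I_0$, Lemma 4.2 applies with $\Gamma=I_0(\lambda)+1$. The convergence in Lemma 3.3(a) is uniform for bounded $s$, by monotonicity. Hence
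$$\widetilde P(\lambda)=e^{-NI_n^-(\lambda)+o(N)}.$$

The functions $I_n^-$ are locally bounded and equicontinuous, because $J_-$ is jointly continuous. Letting $\delta\to0$ in (4.1) proves the theorem. ∎

### 4.3. Proof of the upper tail (Theorem 2.3)

**Step 1: Reduction to one exceptional row and column.** Fix a small $\delta>0$. By the standard net bound for sub-Gaussian matrices, there is $C_0>\lambda$ with $\mathbb P[\lambda_{\max}(K)>C_0]\le e^{-N/\delta}$.

We define thresholds $1=M_1<M_2<\cdots$ recursively. Given $M_j$, let $\varepsilon_j=\varepsilon(M_j,\delta)$ be as in Lemma 3.2. Let $\mathcal V_j$ and $L_j=L(\varepsilon_j)$ be as in Lemma 3.1(c). Choose $M_{j+1}$ so large that, for large $n$, the integer $k_j=\lceil C_0N/M_{j+1}\rceil$ satisfies
$$k_jL_j\le\delta N,\qquad \binom N{k_j}(6C_0/\delta)^{k_j}\le e^{\delta N}. \tag{4.2}$$

Suppose $\lambda\le\lambda_{\max}(K)\le C_0$, with unit eigenvector $x$. By pigeonholing, for some $j\le\lceil C_0/\delta\rceil$ the terms $\langle g_i,x\rangle^2$ lying in $(M_j,M_{j+1}]$ sum to at most $\delta N$. Let $\mathsf I$ be a set of $k_j$ rows that contains every $i$ with $\langle g_i,x\rangle^2>M_{j+1}$. Let $A_{\mathsf I}$ be the corresponding submatrix.

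A fixed $\delta/(2C_0)$-net of $S^{k_j-1}$ contains a point $y$ with $\langle y,A_{\mathsf I}x\rangle^2\ge|A_{\mathsf I}x|^2-\delta N$. With $b=N^{-1/2}A_{\mathsf I}^\top y$, we obtain
$$\langle b,x\rangle^2+\frac1N\sum_{i\notin\mathsf I}\ell_{M_j}(\langle g_i,x\rangle)\ge\lambda-2\delta.$$
Also $x\in T_{\varepsilon_j}(v)$ for some $v\in\mathcal V_j$. By (4.2), there are at most $e^{2\delta N}$ choices of $(j,\mathsf I,y,v)$.

For each choice, condition on $A_{\mathsf I}$ and apply Lemma 3.2 with $r(x)=\langle b,x\rangle^2$. Then remove the truncation, enlarge $T_{\varepsilon_j}(v)$ to the sphere, and add $k_j$ independent copies of $g^v$. Each of these operations increases the maximum. We arrive at the squared norm of the matrix obtained by stacking $b^\top$ on an independent copy of $N^{-1/2}A^v$. Therefore
$$\mathbb P[\lambda_{\max}(K)\ge\lambda]\le e^{3\delta N}\Big(\max_{j,\mathsf I,y,v}\mathbb E\,p_+(\lambda-3\delta;\hat s,\hat t_0+\hat t_1,\hat c)+e^{-N/\delta}\Big). \tag{4.3}$$
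Here, with $\mathsf S=\operatorname{supp}v$,
$$\hat s=|A^vv|^2/N,\qquad\hat t_0=|b_{\mathsf S^c}|^2,\qquad \hat c=|\langle b,v\rangle|,\qquad\hat t_1=|b_{\mathsf S}|^2-\hat c^2 .$$

**Step 2: Upper bound on the probability.** The three variables $\hat s$, $\hat t_0$ and $(\hat t_1,\hat c)$ are independent. The quantity $N|b_{\mathsf S}|^2$ is at most the sum of squares of the entries in the block $\mathsf I\times\mathsf S$. By (4.2), this block has at most $\delta N$ entries. For any $0<\rho'<\rho$, Chernoff's bound gives
$$\mathbb P[\hat s\ge s]\le e^{-N\Lambda^+(s)},\qquad \mathbb P[\hat t_0\ge t_0]\le e^{-n\Lambda^+(Nt_0/n)},$$
$$\mathbb P[\hat t_1+\hat c^2\ge u]\le(\mathbb Ee^{\rho'\xi^2})^{\delta N}e^{-N\rho'u}.$$

Project $(\hat s,\hat t_0,\hat t_1,\hat c)$ onto the box
$$\mathcal B=[1,\lambda]\times[\gamma,\lambda]\times[0,\lambda]\times[0,\sqrt\lambda].$$
This costs at most a factor $8$ in (4.3). Indeed, (3.1) applies if no coordinate is lowered, and otherwise $p_+=1$ at the projected point.

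Divide $\mathcal B$ into finitely many small boxes. On each one, bound $p_+$ using (3.1) and Lemma 3.3(b) at the upper corner. Apply the Chernoff bounds at the lower corner, lowering $t_0$ slightly to absorb $n/N-\gamma$. Since $J_+$ is uniformly continuous on compact sets, we may let $n\to\infty$, refine the boxes, and let $\delta\to0$. The result is
$$\liminf_n-\frac1N\log\mathbb P[\lambda_{\max}(K)\ge\lambda]\ge\inf_{\mathcal B}\big\{\Lambda^+(s)+\gamma\Lambda^+(t_0/\gamma)+\rho'(t_1+c^2)+J_+(\lambda;s,t_0+t_1,c)\big\}.$$

Now let $\rho'\uparrow\rho$. Suppose first that $\rho=\infty$. The infimum is at most $I_0(\lambda)$, so near-minimizers have $t_1+c^2\to0$. By continuity of $J_+$, the limit is at least $I^+(\lambda)$.

Suppose next that $\rho<\infty$. For any fixed unit vector $y$ and independent copies $\xi_i$ of $\xi$,
$$\mathbb P\Big[\sum_iy_i\xi_i\ge u\Big]\ge\prod_{i:\,y_i\ne0}\mathbb P[\operatorname{sgn}(y_i)\xi\ge|y_i|u]=e^{-(\rho+o(1))u^2}\qquad(u\to\infty).$$
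So only $\theta\le\rho$ contributes to $\Lambda_y^+$, and $\Lambda^+$ is $\rho$-Lipschitz. Hence
$$\gamma\Lambda^+(t_0/\gamma)+\rho t_1\ge\gamma\Lambda^+((t_0+t_1)/\gamma),$$
and the limit is again at least $I^+(\lambda)$.

**Step 3: Lower bound on the probability.** Fix $k$ and $L$, unit vectors $y\in\mathbb R^k$ and $v\in\mathbb R^L\subset\mathbb R^n$, and numbers $s\ge1$, $t\ge\gamma$, $c\ge0$ such that
$$\mathcal C:=\Lambda_v^+(s)+\gamma\Lambda_y^+(t/\gamma)+\rho c^2<\infty.$$
Fix $\lambda'>\lambda$ and a small $\delta<\gamma/2$. Let $A_{\mathsf I}$ consist of the first $k$ rows of $A$, and $A'$ of the others. Put
$$b=N^{-1/2}A_{\mathsf I}^\top y,\qquad a=N^{-1/2}A'v.$$
Let $b_0$ be $b$ with its first $L$ coordinates set to zero, and let $\tilde b=cv+b_0$.

We use Cramér's lower bound together with the truncation step in its proof [DZ98, Theorem 2.2.3]. Namely, for $W\ge0$ and $u<\operatorname{ess\,sup}W$, the quantity
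$$\sup_{\theta\ge0}\{\theta u-\log\mathbb E[e^{\theta W};W\le M_0]\}$$
decreases to the untruncated transform as $M_0\to\infty$. Consider the events
$$\mathcal E_1=\{|b-\tilde b|\le\delta,\ |b_0|^2\ge t-\delta,\ N\|b_0\|_\infty^2\le M_0\},$$
$$\mathcal E_2=\{|a|^2\ge s-\delta,\ N\|a\|_\infty^2\le M_0\}.$$
For large $M_0$ and then large $n$,
$$\mathbb P[\mathcal E_1]\ge e^{-N(\gamma\Lambda_y^+(t/\gamma)+\rho c^2+\delta)},\qquad\mathbb P[\mathcal E_2]\ge e^{-N(\Lambda_v^+(s)+\delta)}.$$
To obtain the condition $|b-\tilde b|\le\delta$, we require $|A_{ij}-c\sqrt Ny_iv_j|\le\delta\sqrt{N/(kL)}$ for $i\le k$ and $j\le L$. This is independent of $b_0$. By Assumption 3, it has probability at least $e^{-\rho c^2N-o(N)}$.

Condition on $A_{\mathsf I}$ in $\mathcal E_1$. After replacing each remaining sample by a copy of $g^v$, the matrix $N^{-1/2}A'$ becomes $X=av^\top+ZP_v$. Choose $C_0$ with $\mathbb P[\|Z\|>C_0]\le e^{-N/\delta}$. By (3.1), the event
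$$\mathcal E_3=\mathcal E_2\cap\{\|Z\|\le C_0\}\cap\Big\{\max_{x\in S^{n-1}}\big(\langle\tilde b,x\rangle^2+|Xx|^2\big)\ge\lambda'\Big\}$$
has conditional probability at least
$$\mathbb P[\mathcal E_2]\big(\tfrac18p_+(\lambda';s-\delta,t-\delta,c)-e^{-N/\delta}\big).$$

Given $a$, the law of $X$ is invariant under left rotations fixing $a$ and right rotations fixing $v$ and $b_0$. These rotations preserve $\mathcal E_3$. Applying independent Haar rotations of both kinds, we may choose a maximizer $x$ with two properties on $\mathcal E_3$:

- The component of $x$ orthogonal to $v$ and $b_0$ is rotation invariant. Since $b_0/|b_0|$ has entries $O(N^{-1/2})$, we have $\|P_vx\|_\infty\to0$ in conditional probability.
- The component of $Xx$ orthogonal to $a$ is rotation invariant. Since $a/|a|$ has entries $O(N^{-1/2})$ and $|Xx|$ is bounded, the conditional mean of $N^{-1}\sum_i(\sqrt N(Xx)_i)^4$ is at most a constant $C_1(M_0,C_0)$.

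Choose $M\ge\max(1,4C_1/\delta)$, and then $\varepsilon=\varepsilon(M,\delta)$. We have $u^2-\ell_M(u)\le u^4/M$. By Markov's inequality and Lemma 3.1(c), with conditional probability at least $1/2$ we have $x\in T_\varepsilon(v)$ and truncation lowers the value at $x$ by at most $\delta$.

Apply Lemma 3.2 in the reverse direction, with $r(x)=\langle\tilde b,x\rangle^2$, to return to $A'$. Since $\langle b,x\rangle^2\le|A_{\mathsf I}x|^2/N$ and $|b-\tilde b|\le\delta$, the resulting event implies
$$\lambda_{\max}(K)^{1/2}\ge(\lambda'-2\delta)^{1/2}-\delta\ge\lambda^{1/2}$$
for small $\delta$. The error terms $e^{-N/\delta}$ are negligible for small $\delta$, because $\mathcal C$ and $J_+$ are finite. Let $n\to\infty$, then $\delta\to0$, then $\lambda'\downarrow\lambda$. By Lemma 3.3(b),
$$\limsup_n-\frac1N\log\mathbb P[\lambda_{\max}(K)\ge\lambda]\le\mathcal C+J_+(\lambda;s,t,c).$$
Taking the infimum over $k,L,y,v,s,t,c$ completes the proof. ∎

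## 5. Analysis of examples

### 5.1. Universality near the edge

*Proof of Proposition 2.5.* Choose $M$ such that $\mathbb E\ell_M(\langle g,v\rangle)\ge1-\gamma/2$ for all $n$ and $v$. Hoeffding's lemma gives
$$\Lambda_n^-(s)\ge c_0:=\gamma^2/(2M^2)\qquad\text{for } s\le1-\gamma.$$
For $s\ge1-\gamma$, we have $J_-(\lambda;s)=I_0(\lambda)$ by (2.2). So $I_n^-(\lambda)=I_0(\lambda)$ whenever $I_0(\lambda)\le c_0$. ∎

### 5.2. Log-concave samples

*Proof of Proposition 2.6.* Each marginal $\langle g,v\rangle$ is log-concave with variance one, so its density is at most $1$ [LV07, Lemma 5.5]. Therefore
$$\mathbb Ee^{-\theta\langle g,v\rangle^2}\le\min\big(1,\sqrt{\pi/\theta}\big)\le\sqrt{\frac{1+2\pi}{1+2\theta}}.$$
It follows that $h(s)-\Lambda_n^-(s)\le\frac12\log(1+2\pi)<1$ for $s\le1$. On the other hand, $h(s_+)\ge h(1-\gamma)\ge h(0.05)>1$. So the correction in (2.3) vanishes. ∎

### 5.3. Sign matrices

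The extremal direction corresponds to two nearly equal columns, a mechanism already discussed in [FHK08].

*Proof of Proposition 2.7.* We first show that there is an absolute constant $\theta_0$ such that, for every unit vector $v$,
$$\mathbb Ee^{-\theta\langle g,v\rangle^2}\le\tfrac12(1+e^{-2\theta})\qquad\text{for }\theta\ge\theta_0. \tag{5.1}$$
Assume $v_1\ge v_2\ge\dots\ge0$. Write $S=\langle g,v\rangle=v_1\xi_1+v_2\xi_2+R$ and $\sigma^2=\mathbb ER^2$. Put
$$d=1-2v_1v_2=(v_1-v_2)^2+\sigma^2.$$

Suppose $d\le1/72$. Given $\xi_1=-\xi_2$, the variable $S$ is a sign sum of variance $d$. The Paley–Zygmund inequality gives
$$\mathbb E[e^{-\theta S^2}\mid\xi_1=-\xi_2]\le1-\tfrac1{12}(1-e^{-\theta d/2})\le1-3d\qquad\text{for }\theta\ge144.$$
Given $\xi_1=\xi_2$, we have $\mathbb ES^2=2-d$ and $\mathbb E(S^2-2)^2\le11d$. For $u\ge0$,
$$e^{-\theta u}\le e^{-2\theta}\big(1-\theta(u-2)\big)+\tfrac14(u-2)^2,$$
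because the Taylor remainder divided by $(u-2)^2$ is largest at $u=0$. Hence $\mathbb E[e^{-\theta S^2}\mid\xi_1=\xi_2]\le e^{-2\theta}+3d$. Averaging the two bounds proves (5.1) in this case.

Suppose $d>1/72$. We claim that $\mathbb P[|S|\le\eta]\le3/8$ for a small absolute constant $\eta\le1/100$.

- If $v_3>\eta$, this is the Erdős–Littlewood–Offord inequality for three coefficients.
- If $v_3\le\eta$ and $\sigma\ge1/100$, it follows from the Berry–Esseen theorem applied to $R$.
- If $\sigma<1/100$, then $v_1-v_2>0.11$. So $|S|\le\eta$ forces $|R|\ge0.1$, and Chebyshev's inequality applies.

Thus $\mathbb Ee^{-\theta S^2}\le3/8+e^{-\theta\eta^2}\le1/2$ for large $\theta$. This completes the proof of (5.1).

Equality holds in (5.1) for $v_*=(e_1+e_2)/\sqrt2$, and
$$\Lambda_{v_*}^-(s)=\frac s2\log s+\frac{2-s}2\log(2-s),\qquad 0<s\le1.$$
The supremum defining this transform is attained at $\theta=\frac12\log\frac{2-s}s$, which exceeds $\theta_0$ for $s$ below some absolute $s_0>0$. So $\Lambda^-=\Lambda_{v_*}^-$ on $(0,s_0]$.

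Finally, $J_-(\lambda;s_0)\to\infty$ as $\lambda\to0$, while the choice $s=\lambda$ has total cost less than $\log2$. For small $\lambda$, values $s>s_0$ therefore contribute neither to $I^-(\lambda)$ nor to the stated minimum. ∎
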